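\documentclass{amsart}
\usepackage{amssymb}
\usepackage{euscript}
\usepackage[matrix,arrow]{xy}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\half}{{\textstyle\frac{1}{2}}}
\newcommand{\iso}{\cong}
\renewcommand{\O}{\EuScript{O}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\MF}{\mathit{MF}}
\newcommand{\Dsing}{D^\pi_{\mathrm{sing}}}
\newcommand{\F}{\EuScript{F}}
\newcommand{\A}{\EuScript{A}}
\newcommand{\B}{\EuScript{B}}
\newcommand{\scrC}{\EuScript{C}}
\newcommand{\scrD}{\EuScript{D}}
\newcommand{\scrH}{\EuScript{H}}
\newcommand{\scrK}{\EuScript{K}}
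\newcommand{\scrN}{\EuScript{N}}
\newcommand{\scrP}{\EuScript{P}}
\newcommand{\scrR}{\EuScript{R}}

\begin{document}
\title{The Landau-Ginzburg mirrors of a higher genus curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A proof of Homological Mirror Symmetry usually starts from a recipe which produces a candidate mirror, and then compares its category of branes with the Fukaya category. Different recipes give different spaces, sometimes of different dimensions. One would like to know what these spaces have in common, and whether there are mirrors which no recipe has produced. This paper gives a necessary and sufficient condition for being a mirror of a closed curve of genus at least two.

Let $M$ be such a curve, of genus $g$, equipped with a symplectic form. Write $\F(M)$ for its Fukaya category as defined in \cite{seidel11}, which is a $\Z/2$-graded $A_\infty$-category over $\C$, and $D^\pi(\F(M))$ for the split-closed derived category. According to Katzarkov's proposal, the mirror should be a {\em Landau-Ginzburg model} $(X,W)$. By this we mean any smooth connected complex variety $X$, not necessarily quasi-projective, together with a non-constant regular function $W$. The relevant category is $\Dsing(H)$, the split-closure of Orlov's category of singularities \cite{orlov04} of the scheme $H = W^{-1}(0)$. Removing the other singular fibres does not affect $H$, so we always assume that $W$ has no critical value other than $0$.

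Seidel \cite{seidel11} proved that $D^\pi(\F(M)) \iso \Dsing(H)$ for $g = 2$ and one particular threefold, and asked whether the same holds for the model originally constructed by Katzarkov (see \cite{kkoy09}). Efimov \cite{efimov12} extended Seidel's theorem to all $g$. The most general result of this kind that we know of is due to Pascaleff and Sibilla \cite{ps21} (see also \cite{ps22}). It applies to threefolds whose zero fibre is a normal crossing surface with orientable dual complex, and with a trivalent configuration of rational curves as its singular locus. Such configurations recur throughout the subject \cite{gkr17,aek24}. So far, they have appeared as a hypothesis or as the outcome of a construction. We will show that the Fukaya category forces them.

Call a scheme a {\em trivalent curve} if it is a connected reduced proper curve, each of its singular points is formally isomorphic to the union of the coordinate axes in $\C^3$, and its smooth locus is a disjoint union of copies of $\C^*$. The singular points and the copies of $\C^*$ are the vertices and edges of a trivalent graph, in which loops are allowed. The first Betti number of that graph is called the genus.

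\begin{theorem} \label{th:main}
Let $M$ be a closed curve of genus $g \geq 2$. Let $(X,W)$ be a Landau-Ginzburg model of any dimension, and $Z = \{dW = 0\}$ its critical scheme. The following are equivalent:
\begin{itemize}
\item[(i)] $D^\pi(\F(M)) \iso \Dsing(H)$ as $\C$-linear triangulated categories.
\item[(ii)] For some $\lambda \in \C^*$, the $\Z/2$-graded $A_\infty$-category $\F(M)$ is Morita equivalent to the dg category of matrix factorizations of $\lambda W$.
\item[(iii)] The dimension of $X$ is odd, $Z$ is a trivalent curve of genus $g$, and the restriction of the canonical bundle $K_X$ to $Z$ is trivial.
\end{itemize}
\end{theorem}

The implication from (iii) to (ii) extends the theorem of \cite{ps21} to all dimensions. Its proof follows the gluing strategy of that paper, but takes the theorems of Seidel and Efimov as its only symplectic input. The main new point is the implication from (i) to (iii). There, nothing is assumed about the singularities of $H$, about the dimension or compactness of $Z$, or about $K_X$, and the equivalence need not lift to the cochain level. One finds that the superpotential of any mirror is \'etale locally the sum of $x_1x_2x_3$ and a quadratic form. In particular, the zero fibre of a three-dimensional mirror is automatically reduced with normal crossings. Along the way, we determine all $\Z/2$-graded dg enhancements of $D^\pi(\F(M))$ (Corollary \ref{th:enhancements}).

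Two limitations should be mentioned. The theorem decides whether a given model is a mirror, but does not say which trivalent graphs are realized by algebraic models. Also, it is essential that $X$ is a variety: the orbifold mirror $[\C^3/(\Z/5)]$ from \cite{seidel11} has an isolated critical point.

\section{Overview}

Here is the plan of the proof, together with some notation. Throughout, $n = \dim X$. Set $m = 2g+1$, and let $\Z/m$ act on $\C^3$ with weights $(1,1,-2)$. Let $X_g$ be the toric crepant resolution of the quotient, and $W_g$ the function on it induced by
\begin{equation} \label{eq:w}
-v_1v_2v_3 + v_1^m + v_2^m + v_3^m.
\end{equation}

\begin{theorem}[Seidel \cite{seidel11} for $g=2$, Efimov \cite{efimov12} for $g \geq 3$] \label{th:se}
There is an equivalence of triangulated categories $D^\pi(\F(M)) \iso \Dsing(W_g^{-1}(0))$.
\end{theorem}

The first half of the argument concerns a family of dg categories $\scrC_g(q)$, $q \in \C^*$, obtained by gluing copies of the matrix factorization category of $x_1x_2x_3$ along a trivalent graph. A flop shows that the choice of graph is irrelevant. The local piece is freely generated by two exact triangles, and this implies that any dg category with the same underlying triangulated category again belongs to the family (Sections \ref{sec:localization}--\ref{sec:graphs}). Every model satisfying (iii) gives a member of the family, and rescaling $W$ gives all the others (Section \ref{sec:trivalent}). At that point we know that (iii) implies (ii). We also know that under assumption (i), the dg category of $(X,W)$ is equivalent to that of $(X_g,\lambda W_g)$ for some $\lambda$.

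The second half extracts geometry from that equivalence. The Calabi-Yau property shows that $n$ is odd, and provides a Hochschild homology class which trivializes $K_X|Z$ (Section \ref{sec:cy}). This does not yet bound the size of $Z$. For that we use the connection on periodic cyclic homology, whose relevant exponents are $\pm\half$ for $X_g$ (Section \ref{sec:derham}). Saito's Hodge theory converts this global information into a local inequality for the minimal exponent,
\begin{equation} \label{eq:bound}
\tilde\alpha_p(W) \geq \frac{n-1}{2} \quad \text{for all } p \in Z
\end{equation}
(Section \ref{sec:exponent}). For a weighted homogeneous isolated singularity, $n - 2\tilde\alpha$ is what physicists call the central charge, so \eqref{eq:bound} says that the central charge is at most the complex dimension of $M$. The inequality reduces $W$ to a log canonical function of three variables. Counting the dimension of Hochschild homology then eliminates all local models except $x_1x_2x_3$ (Section \ref{sec:end}).

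\section{Localization\label{sec:localization}}

From now on, a {\em category} without further qualification is a small $\Z/2$-graded dg category over $\C$ which is pretriangulated and split-closed. Functors, equivalences and limits are understood in the homotopical sense, and $H^0$ denotes the underlying triangulated category. A functor $\A \rightarrow \B$ is a {\em localization} if it identifies $\B$ with the split-closure of the quotient of $\A$ by the kernel $\scrN$. Recall from \cite{drinfeld04} that $H^0(\A/\scrN)$ is the Verdier quotient, and that there is an exact triangle
\begin{equation} \label{eq:quotient}
\hom_\A(-,A_1) \otimes_{\scrN} \hom_\A(A_0,-) \longrightarrow \hom_\A(A_0,A_1) \longrightarrow \hom_{\A/\scrN}(A_0,A_1).
\end{equation}
The following form of the Mayer-Vietoris principle is standard. What matters for us is that its conditions can be checked on $H^0$.

\begin{lemma} \label{th:square}
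Consider a commutative square of categories
\[
\xymatrix{ \A \ar[r] \ar[d]_F & \B \ar[d] \\ \A' \ar[r] & \B' }
\]
whose bottom arrow is a localization. Let $\scrN$, $\scrN'$ be the kernels of the horizontal arrows. The square is cartesian if and only if the following hold: the top arrow is a localization; $F$ restricts to an equivalence $\scrN \rightarrow \scrN'$; and $F$ is bijective on $\Hom^*(A_0,A_1)$ whenever one of the $A_i$ lies in $\scrN$.
\end{lemma}

\proof Suppose that the square is cartesian. Then $\scrN \iso \scrN'$, and the fibre of $\hom_\A \rightarrow \hom_\B$ agrees with that of $\hom_{\A'} \rightarrow \hom_{\B'}$. This gives the last condition. By \eqref{eq:quotient}, it also shows that $\A/\scrN \rightarrow \B$ is full and faithful. For any object $B$ of $\B$, the image of $B \oplus B[1]$ in $\B'$ lies in the dense triangulated subcategory $\A'/\scrN'$. Hence $B \oplus B[1]$ lifts to $\A$, and the top arrow is a localization.

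Conversely, assume the three conditions, and consider the functor from $\A$ to the fibre product. Both categories satisfy the conditions, so \eqref{eq:quotient} shows that the functor is full and faithful. Its image is a thick subcategory which contains the kernel of the localization onto $\B$, and which split-generates $\B$. Hence it is everything. \qed

Write $\MF(X,W)$ for the split-closure of the dg category of matrix factorizations. We use the following properties.
\begin{itemize}
\item $H^0(\MF(X,W)) \iso \Dsing(H)$ \cite{orlov12}. Morphism spaces are the hypercohomology groups of $\Z/2$-graded complexes of sheaves. The cohomology sheaves of these complexes are coherent $\O_Z$-modules, and commute with \'etale pullback.
\item Restriction to the complement of a closed subset $S \subset X$ is a localization. Its kernel is split-generated by the coherent sheaves on $(H \cap S)_{\mathrm{red}}$ \cite{orlov11,chen10}. In particular, coherent sheaves on $Z_{\mathrm{red}}$ split-generate $\MF(X,W)$.
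\item Adding an even number of squares of new variables to $W$ does not change the category. This is Kn\"orrer periodicity \cite{orlov04}, and is compatible with restriction to open subsets.
\end{itemize}
If $Y \rightarrow X$ is \'etale and an isomorphism over $S$, the first two properties allow us to apply Lemma \ref{th:square}. Omitting $W$ from the notation, we get
\begin{equation} \label{eq:excision}
\MF(X) \iso \MF(Y) \times_{\MF(Y \setminus S)} \MF(X \setminus S).
\end{equation}

\section{The pair of pants}

Let $R = \C[t,t^{-1}]$, and let $\scrR$ be the category of perfect $\Z/2$-graded dg modules over $R$. Since $R$ is a localization of a free algebra, isomorphism classes of functors $\scrR \rightarrow \scrD$ correspond to isomorphism classes of pairs consisting of an object of $H^0(\scrD)$ and an automorphism of it. For $c \in \C^*$, let $\sigma_c$ be the autoequivalence of $\scrR$ given by the pair $(R[1],c/t)$. Its square is isomorphic to the identity.

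This category arises from Morse-Bott functions, and we need to keep track of a sign. Suppose that $n \geq 3$ is odd, and that the scheme $Z$ is a smooth connected affine curve. The Hessian is a nondegenerate quadratic form on the normal bundle $N$. The object $\O_Z$ split-generates $\MF(X,W)$, and its endomorphism algebra is the Clifford algebra $\mathit{Cl}(N)$, as one sees from the Koszul resolution (compare \cite{beh87,teleman16}). An {\em orientation} is a section $\nu$ of $\det N \subset \mathit{Cl}(N)$ with $\nu^2 = 1$. If one exists, the form has trivial discriminant. By Tsen's theorem it is then hyperbolic over the function field, and hence over $Z$. Therefore $\mathit{Cl}(N) = \End(\Sigma)$ for a $\Z/2$-graded vector bundle $\Sigma$ whose grading operator is $\nu$.

Projection to a line subbundle of the even part of $\Sigma$ defines a direct summand of $\O_Z$, which we call a {\em spinor} for $\nu$. It is a split-generator, with endomorphism algebra $\C[Z]$. Two spinors for $\nu$ differ by a line bundle. They are therefore isomorphic after removing finitely many points of $Z$, and outright if $Z \iso \C^*$. Reversing $\nu$ shifts spinors by $[1]$, and \'etale pullback preserves them.

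Now let $Z \iso \C^*$, with a coordinate $t$, and let $\Omega$ be a generator of $K_X|Z$. Choose a frame $(\xi_2,\dots,\xi_n)$ of $N$ with $\Omega(t\partial_t,\xi_2,\dots,\xi_n) = 1$. The determinant of the Hessian in this frame is an invertible function $h(\Omega)$ on $Z$, independent of the frame and of $t$. We call $\Omega$ {\em normalized} if $h(\Omega) = -1$. In that case $\xi_2 \wedge \cdots \wedge \xi_n$, multiplied by a fixed constant which depends only on $n$, is an orientation. Its spinor and the function $t$ define an equivalence
\begin{equation} \label{eq:edge}
\MF(X,W) \iso \scrR.
\end{equation}
Replacing $\Omega$ by $-\Omega$ changes \eqref{eq:edge} by the shift, and replacing $t$ by $c/t$ changes it by $\sigma_c$.

Set $\scrP = \MF(\C^3,x_1x_2x_3)$. The form $dx_1 \wedge dx_2 \wedge dx_3$ is normalized along each punctured axis. Restricting to $\{x_i \neq 0\}$ and using \eqref{eq:edge} with $t = x_i$, we get three localizations
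\[
r_1,r_2,r_3: \scrP \longrightarrow \scrR.
\]
Their product is restriction to $\C^3 \setminus \{0\}$, hence also a localization. For any odd $n \geq 3$, the same category and functors are obtained from
\begin{equation} \label{eq:model}
W_0 = x_1x_2x_3 + \half(x_4^2 + \cdots + x_n^2), \qquad \Omega_0 = dx_1 \wedge \cdots \wedge dx_n.
\end{equation}
Indeed, Kn\"orrer periodicity preserves spinors up to a shift. By cyclic symmetry the shift is the same for all three axes, so it can be absorbed into the equivalence.

We will use two kinds of symmetries of $\scrP$. First, the $r_i$ can be permuted arbitrarily by autoequivalences: take a permutation of the coordinates, followed by the shift if the permutation is odd. Secondly, if $\lambda_1\lambda_2\lambda_3 = 1$, rescaling the coordinates gives an autoequivalence which changes each $r_i$ by $t \mapsto \lambda_i t$.

Let $L_i$ be the structure sheaf of the plane $\{x_i = 0\}$. It split-generates the kernel of $r_i$, and the three $L_i$ split-generate $\scrP$. For $\{i,j,k\} = \{1,2,3\}$, the factorizations $x_i \cdot x_jx_k$ give
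\begin{equation} \label{eq:pants}
\begin{aligned}
& \Hom^0(L_i,L_i) = \C[x_j,x_k]/(x_jx_k), && \Hom^1(L_i,L_i) = 0, \\
& \Hom^1(L_i,L_j) = \C[x_k]\, a_{ji}, && \Hom^0(L_i,L_j) = 0,
\end{aligned}
\end{equation}
where $a_{ij}a_{ji} = -x_k$. Hence, the identities and the alternating words $\cdots a_{ji}a_{ij}a_{ji}$ form a basis of this algebra. Note also that $r_i(L_j)$ is isomorphic to $R$ up to shift. The exact sequences
\[
0 \rightarrow L_1 \rightarrow \O/(x_1x_2) \rightarrow L_2 \rightarrow 0, \qquad
0 \rightarrow L_2 \rightarrow \O/(x_1x_2) \rightarrow L_1 \rightarrow 0,
\]
together with the isomorphism $\O/(x_1x_2) \iso L_3[1]$, give two exact triangles. Their arrows generate the respective morphism modules. Up to nonzero constants, they are therefore $(a_{31},a_{23},a_{12})$ and $(a_{32},a_{13},a_{21})$.

\begin{lemma} \label{th:pants}
Let $\scrD$ be a category, and $\Psi: H^0(\scrP) \rightarrow H^0(\scrD)$ a $\C$-linear exact equivalence. Then there is an equivalence $\scrP \rightarrow \scrD$ which takes $L_i$ to $\Psi(L_i)$, and each $x_k \in \Hom^0(L_i,L_i)$ to a nonzero multiple of $\Psi(x_k)$.
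\end{lemma}

That the two triangles control the $A_\infty$-structure was shown in a graded setting in \cite{aaeko13}. Our argument is based on the gluing of triangles from \cite{dk18,hkk17}.

\proof Take the category of perfect $\Z/2$-graded modules over the $A_2$ quiver, and in it the full subcategory formed by the three objects of the basic exact triangle, shifted so that the three arrows are odd. Its cohomology is spanned by the identities and the arrows. Since the quiver has no relations, every exact triangle in any category is the image of this one under a dg functor.

Take two cofibrant models $\A_1,\A_2$ of this subcategory. Identify their object sets so that the arrows run in opposite cyclic orders, and form the free product $\A_1 * \A_2$ over the common object set. Split each $\A_l$, as a complex, into the identities and a complement. The free product is then the sum of the identities and of the alternating tensor products of the two complements. Hence its cohomology has a basis consisting of the identities and of the composable words whose letters are taken alternately from the two triangles.

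The two triangles in $\scrP$ define a dg functor $\A_1 * \A_2 \rightarrow \scrP$. By \eqref{eq:pants} it takes a basis to a basis, so it is a Morita equivalence. Their images under $\Psi$ define a dg functor $\A_1 * \A_2 \rightarrow \scrD$. Now $\Psi$ need not respect the isomorphism $[2] \iso \id$. However, the discrepancy on $L_i$ is a unit in $\C[x_j,x_k]/(x_jx_k)$, hence a constant. So $\Psi$ respects compositions of homogeneous elements of \eqref{eq:pants} up to nonzero constants. The second functor is therefore a Morita equivalence as well, and comparing the two proves the statement. \qed

\section{Graphs\label{sec:graphs}}

The next construction is a version of that in \cite{ps21}; for the corresponding picture on the symplectic side, see also \cite{lee16}. Let $\Gamma$ be a connected trivalent graph of genus $g$, with a number $c_e \in \C^*$ for each edge. Number the half-edges at each vertex, and define
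\begin{equation} \label{eq:graph}
\scrC(\Gamma,c) = \lim \Big( \prod_{\text{vertices}} \scrP \longrightarrow \prod_{\text{half-edges}} \scrR \longleftarrow \prod_{\text{edges}} \scrR \Big).
\end{equation}
The first arrow is $(r_1,r_2,r_3)$ on each factor, and the second one is $(\id,\sigma_{c_e})$. The diagram has no composable arrows, so its limit depends only on the isomorphism classes of the functors. In particular, it is independent of the ordering of the two ends of an edge. By the permutation symmetry of $\scrP$, it is also independent of the numbering.

\begin{proposition} \label{th:flop}
Up to equivalence, $\scrC(\Gamma,c)$ depends only on $g$ and $q = \prod_e c_e$.
\end{proposition}

\proof The rescaling symmetry transfers an arbitrary factor from one edge to an adjacent one. Since $\Gamma$ is connected, only $\Gamma$ and $q$ matter. Any two connected trivalent graphs of the same genus are related by Whitehead moves on edges which are not loops \cite{ht80}. Consider such an edge $e$. We may assume that $c_e = 1$.

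Let $\C^*$ act on $\C^4$ with weight $1$ on the coordinates $a_1,a_2$ and weight $-1$ on $b_1,b_2$. Take $W = a_1a_2b_1b_2$, and consider the two quotients $Y_+ = \{a \neq 0\}/\C^*$ and $Y_- = \{b \neq 0\}/\C^*$. The first one is covered by two copies of $\C^3$, with coordinates
\[
(a_2/a_1,\, a_1b_1,\, a_1b_2), \qquad (a_1/a_2,\, a_2b_2,\, a_2b_1).
\]
In both charts $W$ is the product of the coordinates, and the standard volume forms agree. By \eqref{eq:excision}, $\MF(Y_+,W)$ is the part of \eqref{eq:graph} belonging to $e$ and its endpoints. The functors associated to the four remaining half-edges are the restrictions to $\{a_ib_j \neq 0\}$, followed by \eqref{eq:edge} with $t = a_ib_j$. The same description applies to $Y_-$, with the same four open sets, coordinates and volume form. The difference is that the half-edges are now paired according to the value of $j$ instead of $i$.

The equivariant factorizations on $\C^4$ built from $\O$ and $\O(1)$ form a subcategory which restricts to a Morita equivalence on both $Y_+$ and $Y_-$ \cite{segal11,bfk19}. The resulting equivalence $\MF(Y_+,W) \iso \MF(Y_-,W)$ commutes with restriction to the common open sets. This realizes a Whitehead move, without changing $q$. Since the numbering of half-edges is arbitrary, we obtain either of the two moves on $e$. \qed

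We denote this category by $\scrC_g(q)$.

\begin{proposition} \label{th:rigid}
Let $\scrD$ be a category such that $H^0(\scrD) \iso H^0(\scrC_g(q))$ as $\C$-linear triangulated categories. Then $\scrD \iso \scrC_g(q')$ for some $q' \in \C^*$.
\end{proposition}

\proof Choose $\Gamma$ to be bipartite, for instance a cycle of length $2g-2$ in which every second edge is doubled. Then \eqref{eq:graph} becomes
\[
\scrC = \scrC_+ \times_{\scrC_0} \scrC_-,
\]
where $\scrC_\pm$ are products of copies of $\scrP$ indexed by the vertices of either colour, and $\scrC_0$ is a product of copies of $\scrR$ indexed by the edges. The functors $\scrC_\pm \rightarrow \scrC_0$ are localizations. By Lemma \ref{th:square}, so are the functors from $\scrC$ to $\scrC_\pm$ and $\scrC_0$.

Use the given equivalence $\Psi: H^0(\scrC) \rightarrow H^0(\scrD)$ to transport the three kernels to $\scrD$, and let $\scrD_\pm$, $\scrD_0$ be the associated localizations. On the level of $H^0$, the resulting square is identified with the previous one by $\Psi$. Applying Lemma \ref{th:square} again, we find that
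\[
\scrD \iso \scrD_+ \times_{\scrD_0} \scrD_-.
\]
Moreover, $\scrD_\pm$ and $\scrD_0$ split into factors $\scrD_v$ and $\scrD_e$ indexed by vertices and edges. Lemma \ref{th:pants} provides equivalences $\scrP \iso \scrD_v$.

Suppose that $e$ is the $i$-th edge at $v$. The composition $\scrP \iso \scrD_v \rightarrow \scrD_e$ kills $L_i$, hence factors through $r_i$. To determine the resulting functor $\scrR \rightarrow \scrD_e$, look at $L_j$ and its endomorphism $x_i$, for some $j \neq i$. This shows that the functor takes $R$ to the same object as $\Psi$ does, and $t$ to the same automorphism up to a nonzero constant. In particular, it is an equivalence. It follows that the equivalences coming from the two ends of $e$ differ by $\sigma_{c_e'}$ for some $c'_e \in \C^*$. Hence $\scrD \iso \scrC(\Gamma,c')$. \qed

\section{Trivalent critical loci\label{sec:trivalent}}

\begin{lemma} \label{th:normal-form}
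Suppose that $Z$ is formally isomorphic at $p$ to the union of the three axes. Let $t_1,t_2,t_3$ be local coordinates on the normalization of $Z$ at the three points over $p$. Then there are \'etale coordinates on $X$ centered at $p$ in which $W$ is the function $W_0$ from \eqref{eq:model}, and such that for $i \leq 3$, $x_i$ restricts to a constant multiple of $t_i$ on the $i$-th branch.
\end{lemma}

\proof We work in the henselian local ring. The function which equals $t_i$ on the $i$-th branch and vanishes on the others is regular on $Z$. Lift it to a function $x_i$ on $X$. The tangent space of $Z$ is the kernel of the Hessian, and $dx_1,dx_2,dx_3$ are coordinates on it. By the Morse lemma with parameters, we can add further coordinates so that $W = f(x_1,x_2,x_3) + \half(x_4^2 + \cdots + x_n^2)$. The Jacobian ideal of $f$ is then $I = (x_2x_3,x_1x_3,x_1x_2)$.

Since $f$ is singular along the axes, each monomial in its Taylor series is divisible by $x_1x_2x_3$, or by $x_i^2x_j^2$ for some $i \neq j$. Hence $f \equiv f_0$ mod $I^2$, where $f_0 = c\,x_1x_2x_3$. We have $c \neq 0$ because the derivatives of $f$ generate $I$. Write $f = f_0 + \sum g_{ij}\, \partial_if_0\, \partial_jf_0$. Substituting $x_i + \sum_j \eta_{ij}\partial_jf_0$ for $x_i$ turns $f_0$ into
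\[
f_0 + \textstyle\sum_{i,j} (\eta_{ij} + Q_{ij}(\eta))\, \partial_if_0\, \partial_jf_0,
\]
where the $Q_{ij}$ are polynomials with coefficients in the maximal ideal. By Hensel's lemma, the equations $\eta_{ij} + Q_{ij}(\eta) = g_{ij}$ have a solution. The new coordinates agree with the old ones on $Z$. It remains to absorb $c$ into $x_1$. \qed

\begin{proposition} \label{th:lg-graph}
Suppose that $(X,W)$ satisfies condition (iii) of Theorem \ref{th:main}. Then there is a $q \in \C^*$ such that $\MF(X,\lambda W) \iso \scrC_g(\lambda^{2g-2}q)$ for all $\lambda \in \C^*$.
\end{proposition}

\proof For each half-edge, choose an identification of its edge with $\C^*$ such that the coordinate tends to zero at that end. Apply Lemma \ref{th:normal-form} to these coordinates. For each vertex $v$, we get a pointed variety $Y_v$ which is an \'etale neighbourhood both of $v \in X$ and of $0 \in \C^n$. After shrinking $Y_v$, we may assume that its critical locus is connected, and that only its base point maps to a vertex or to the origin. Rescale the coordinates on the edges so that they agree with the $x_i$. The product of the two coordinates on an edge $e$ is then a constant $c_e$.

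Let $\Omega$ be a generator of $K_X|Z$. On each edge, $h(\Omega)$ is an invertible function. At an end lying over $v$, it tends to the value of $-(\Omega_0/\Omega)^2$ at $v$. Hence $h(\Omega)$ is constant on each edge, and the constants for adjacent edges agree. After rescaling, $\Omega$ is therefore normalized along all edges. Then $\Omega = \pm\Omega_0$ along the critical locus of $Y_v$. Exchanging $x_1$ and $x_2$ if necessary, we make the sign positive.

Write $Y_v^*$ for the complement of the base point. Applying \eqref{eq:excision} and \eqref{eq:edge} to $X$ and to $\C^n$ gives
\begin{equation} \label{eq:two-squares}
\begin{aligned}
\MF(X) & \iso \textstyle \big(\prod_v \MF(Y_v)\big) \times_{\prod_v \MF(Y_v^*)} \big(\prod_e \scrR\big), \\
\scrP & \iso \MF(Y_v) \times_{\MF(Y_v^*)} \scrR^3.
\end{aligned}
\end{equation}
For each half-edge at $v$, pullback from $X$ and from $\C^n$ gives two functors $\scrR \rightarrow \MF(Y_v^*)$, where we use the coordinate of that half-edge in both cases. They are defined by spinors for the same orientation, and by the same function. After removing finitely many points from $Y_v^*$, they are therefore isomorphic. The two identifications \eqref{eq:edge} belonging to an edge differ by $\sigma_{c_e}$. Hence the functor out of $\prod_e \scrR$ in the first line of \eqref{eq:two-squares} factors through $\prod_v \scrR^3$ as in \eqref{eq:graph}. Composing cartesian squares gives $\MF(X,W) \iso \scrC(\Gamma,c)$.

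For $\lambda W$, use the coordinates $(\lambda x_1,x_2,x_3,\lambda^{1/2}x_4,\dots,\lambda^{1/2}x_n)$ at each of the $2g-2$ vertices. This multiplies $\prod_e c_e$ by $\lambda^{2g-2}$. \qed

The model $(X_g,W_g)$ satisfies (iii). This is contained in \cite{seidel11,efimov12}, and we recall the computation. The form $dv_1 \wedge dv_2 \wedge dv_3$ trivializes the canonical bundle. The only singular point of the zero fibre of \eqref{eq:w} is the origin, so the singular locus of $W_g^{-1}(0)$ lies in the exceptional set, and is proper. The exceptional divisors correspond to the rays $(k,k,m-2k)/m$ for $1 \leq k \leq g$. For each $0 \leq k \leq g-1$ there are two toric charts in which
\[
W_g = -abc + a^kb^{k+1}(1+c^m) + a^{m-2k}b^{m-2k-2},
\]
and in the one remaining chart, $W_g = a(1 - bc + a^{g-1}(b^m+c^m))$. Thus the zero fibre has normal crossings, with triple points at the origins of the charts with $1 \leq k \leq g-1$. Its singular locus is a trivalent curve. The graph is a ladder with $g-1$ rungs, with one additional edge parallel to the rung at each end. It has genus $g$ and no loops.

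\begin{corollary} \label{th:enhancements}
Suppose that $(X,W)$ satisfies (iii), for instance $(X,W) = (X_g,W_g)$. Then the categories $\scrD$ with $H^0(\scrD) \iso D^\pi(\F(M))$ are, up to equivalence, exactly the $\MF(X,\lambda W)$ for $\lambda \in \C^*$.
\end{corollary}

\proof By Proposition \ref{th:lg-graph}, the categories $\MF(X,\lambda W)$ are exactly the $\scrC_g(q)$, and the same holds for $X_g$. Rescaling $W_g$ does not change its zero fibre. Hence Theorem \ref{th:se} gives $H^0(\scrC_g(q)) \iso D^\pi(\F(M))$ for all $q$. The converse is Proposition \ref{th:rigid}. \qed

Taking $\scrD$ to be the category of perfect modules over $\F(M)$ shows that (iii) implies (ii). Obviously (ii) implies (i). Finally, if $(X,W)$ satisfies (i), the corollary for $X_g$ provides an equivalence
\begin{equation} \label{eq:enhanced}
\MF(X,W) \iso \MF(X',W'), \qquad (X',W') = (X_g,\lambda W_g).
\end{equation}
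It remains to deduce (iii) from this.

\section{The Calabi-Yau condition\label{sec:cy}}

\begin{lemma} \label{th:proper}
If \eqref{eq:enhanced} holds, $Z$ is nonempty and proper.
\end{lemma}

\proof The category is nonzero, so $Z$ is nonempty. If $Z$ is not proper, it contains a closed integral affine curve $C$. The local ring of $H$ at the generic point of $C$ is not regular, so its residue field is not a perfect complex. Hence the endomorphism sheaf of $\O_C$ in $\MF(X,W)$ has support equal to $C$, and its space of sections is infinite-dimensional. But morphism spaces in $\MF(X',W')$ are finite-dimensional. \qed

Consider the complex $\scrK = (\Omega_X^\bullet, -dW \wedge \cdot)$. Its top cohomology sheaf is $K_X|Z$, so there is an edge map
\begin{equation} \label{eq:top}
H^n(X,\scrK) \longrightarrow H^0(Z,K_X|Z).
\end{equation}

We need two facts from \cite[Sections 3--4]{lp13} (see also \cite{preygel11}). First, bimodules over $\MF(X,W)$ can be identified with quasi-coherent factorizations of $W(x) - W(y)$ on $X \times X$. For a line bundle $L$, the functor of tensoring with $L$ corresponds to $\Delta_*L$, and the bimodule dual of the diagonal corresponds to $\Delta_*K_X^{-1}[-n]$. Secondly, the bar resolution of the diagonal gives a Hochschild-Kostant-Rosenberg isomorphism
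\begin{equation} \label{eq:hkr}
\Hom^*(\Delta_*\O_X,\Delta_*L) \iso H^*\big(X,(\Lambda^\bullet T_X \otimes L, \iota_{dW})\big).
\end{equation}
(The reference has $L = \O_X$, but the construction is one of complexes of $\O_X$-modules, so it can be tensored with $L$.) On an affine open set, a cocycle $a = \sum_k a_k$ with $a_k \in \Lambda^kT_X \otimes L$ acts on a free factorization $(E,\delta)$ by
\begin{equation} \label{eq:action}
a_0 + \sum_{k>0} \pm \frac{1}{k!}\langle a_k,(d\delta)^k \rangle.
\end{equation}
To see this, map $E$ to its bar resolution by $\sum_k \pm 1 \otimes \delta^{\otimes k} \otimes 1$, and evaluate the cochain. Equivalently, \eqref{eq:action} is contraction with the exponential of the Atiyah class \cite{kp22}.

\begin{lemma} \label{th:cy}
If \eqref{eq:enhanced} holds, $n$ is odd, and the image of \eqref{eq:top} contains a nowhere vanishing section. In particular, $K_X|Z$ is trivial.
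\end{lemma}

\proof The dual of the diagonal bimodule is Morita invariant, and $X'$ is a threefold with trivial canonical bundle. Hence there is an isomorphism $\Delta_*\O_X \rightarrow \Delta_*K_X$ of parity $n+1$. Near a point $p \in Z$, represent it by a cocycle $a$ as above. Only terms with $k \equiv n+1$ mod $2$ occur. Differentiating the equation $\iota_{dW}a_k = 0$ shows that $a_k(p)$ lies in the $k$-th exterior power of the kernel of the Hessian.

Let $(E,\delta)$ be a Koszul factorization representing the skyscraper sheaf at $p$. Since $W$ vanishes to second order there, $\delta(p) = 0$. Hence any homotopy equivalence is invertible on the fibre $E_p \neq 0$, and this applies to \eqref{eq:action}. Differentiating $\delta^2 = W$ twice, we find that the operators $\partial_\xi\delta(p)$ satisfy the Clifford relations of the Hessian. For $\xi$ in its kernel, they generate a quotient of an exterior algebra. Therefore \eqref{eq:action} acts on $E_p$ as $a_0(p)$ plus a nilpotent operator, and we conclude that $a_0(p) \neq 0$.

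In particular, $n$ is odd. The isomorphisms $\Lambda^kT_X \otimes K_X \iso \Omega_X^{n-k}$ identify the right hand side of \eqref{eq:hkr} with $H^*(X,\scrK)$. The degree $n$ component of our class maps to $a_0|Z$ under \eqref{eq:top}. \qed

\section{The twisted de Rham complex\label{sec:derham}}

\begin{lemma} \label{th:koszul}
Suppose that $Z$ is proper of dimension at most one, and that $K_X|Z$ is trivial. Let $\omega_Z = \EuScript{E}\mathit{xt}^{n-1}(\O_Z,K_X)$. Then $H^*(X,\scrK)$ is concentrated in degrees $n-1$, $n$ and $n+1$, and
\[
\dim H^n(X,\scrK) = h^0(\O_Z) + h^1(\omega_Z), \qquad \dim H^{n \pm 1}(X,\scrK) = h^1(\O_Z).
\]
If $\dim Z = 1$, then $h^1(\omega_Z) \geq 1$.
\end{lemma}

\proof $\scrK$ is the Koszul complex of an ideal of codimension at least $n-1$. Its only cohomology sheaves are therefore $\scrH^{n-1}$ and $\scrH^n \iso \O_Z$. It is self-dual under $R\EuScript{H}\mathit{om}(-,K_X)[-n]$. Dualizing the truncation triangle shows that $\scrH^{n-1} \iso \EuScript{E}\mathit{xt}^{n-1}(\scrH^n,K_X) \iso \omega_Z$. The hypercohomology spectral sequence degenerates for dimension reasons. Finally, Serre duality says that $H^1(Z,-)$ is dual to $\Hom(-,\omega_Z)$. Hence $h^0(\omega_Z) = h^1(\O_Z)$ and $h^1(\omega_Z) = \dim \End(\omega_Z)$. \qed

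A trivalent curve of genus $g$ has $h^0(\O_Z) = h^1(\omega_Z) = 1$. Comparison with the normalization gives $\chi(\O_Z) = (3g-3) - 2(2g-2)$, so $h^1(\O_Z) = g$. For $X'$, the three groups therefore have dimensions
\begin{equation} \label{eq:g2g}
g, \quad 2, \quad g.
\end{equation}

For any Landau-Ginzburg model, set
\[
G = H^*\big(X,(\Omega_X^\bullet[[u]], ud - dW \wedge \cdot)\big).
\]
Reduction mod $u$ embeds $G/uG$ into $H^*(X,\scrK)$. If the latter space is finite-dimensional, $G$ is finitely generated over $\C[[u]]$, by homological perturbation. The localization $G[u^{-1}]$ carries an operator $\Theta$, which acts on \v{C}ech $k$-cochains of $j$-forms by
\begin{equation} \label{eq:theta}
\Theta = u\partial_u + \frac{W}{u} + \frac{k-j}{2}.
\end{equation}
Its commutator with the total differential is half of that differential, so it acts on cohomology. In formulae involving $\Theta$, we tacitly replace $G$ by its image in $G[u^{-1}]$.

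\begin{theorem}[\protect{Efimov \cite[Theorems 1.3 and 1.4]{efimov18}}] \label{th:efimov}
The Hochschild mixed complex of $\MF(X,W)$ is quasi-isomorphic to $R\Gamma(X,(\Omega_X^\bullet,-dW \wedge \cdot,d))$, in such a way that the canonical connection $u\nabla_u$ on periodic cyclic homology corresponds to $\Theta$.
\end{theorem}

The Hochschild mixed complex and its connection are Morita invariant. Hence, as $\Z/2$-graded objects, the map $G \rightarrow H^*(X,\scrK)$ and the operator $\Theta$ depend only on the category $\MF(X,W)$.

\begin{proposition} \label{th:lattice}
For $(X',W')$, the map $G^{\mathrm{odd}} \rightarrow H^{\mathrm{odd}}(X',\scrK)$ is onto, and
\[
(\Theta - \half)^2(\Theta + \half)^2\, G^{\mathrm{odd}} \subset u\,G^{\mathrm{odd}}.
\]
\end{proposition}

\proof By \eqref{eq:g2g} and Nakayama's lemma, $G^{\mathrm{odd}} = G^3$. Write $Z'$ for the critical locus. Fix a vertex $v$, and formal coordinates there in which $W' = x_1x_2x_3$. Define a functional on formal three-forms by
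\[
\rho\big((x_1x_2x_3)^l\, dx_1 \wedge dx_2 \wedge dx_3\big) = l!\,u^l,
\]
and by $\rho = 0$ on all other monomials. It vanishes on the image of $ud - dW' \wedge \cdot$. Hence it induces a $\C[[u]]$-linear map $\rho: G^3 \rightarrow \C[[u]]$, and \eqref{eq:theta} gives
\begin{equation} \label{eq:rho}
\rho \circ \Theta = (u\partial_u - \half) \circ \rho.
\end{equation}
The global volume form on $X'$ is a cocycle, on which $\rho$ takes an invertible value. Dividing by that value, we get $e_1 \in G^3$ with $\rho(e_1) = 1$.

To construct a second class, cover $X'$ by $U_1 = X' \setminus \{v\}$ and an open set $U_2$ which meets $Z'$ exactly in $v$ and the three adjacent edges. Completing along $Z'$ does not change the cohomology sheaves of $\scrK$, hence does not change twisted de Rham cohomology. In particular, the cohomology of $U_1 \cap U_2$ is a sum of three contributions. Along the first edge, the Morse lemma provides formal coordinates $(t,a,b)$, with $t \in \C^*$, in which $W' = ab$. We have
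\[
(ud - dW' \wedge \cdot)(a\,db) = (u - ab)\, da \wedge db,
\]
so the class of $da \wedge db$ is killed by $\Theta$. Extend it by zero to the other two edges, and let $e_2 \in G^3$ be its image under the Mayer-Vietoris boundary map. That map raises the \v{C}ech degree by one, and its image restricts to zero on $U_2$. Hence
\[
\Theta e_2 = \half e_2, \qquad \rho(e_2) = 0.
\]

We claim that $e_2$ is nonzero in $H^3(X',\scrK)$. The volume form turns degree two cocycles of $\scrK$ into vector fields annihilating $W'$. These are tangent to $Z'$, and those coming from coboundaries vanish along $Z'$. Near a vertex, such a field has the form $\sum_i f_ix_i\partial_i$ with $\sum_i f_i = 0$. It therefore vanishes at the vertex, and its eigenvalues along the three branches add up to zero. The form $da \wedge db$ corresponds to a nonzero constant multiple of $t\partial_t$, because $h$ of the volume form is constant, as in the proof of Proposition \ref{th:lg-graph}. If the claim were false, our class on $U_1 \cap U_2$ would be the difference of classes on $U_1$ and $U_2$. The first of those would give a vector field on $Z'$ vanishing at all vertices, whose eigenvalue sum is nonzero at $v$ and zero at the other vertices. This is impossible, since the two eigenvalues on each projective line cancel.

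Hence $e_1,e_2$ reduce to a basis of $H^3(X',\scrK)$. This proves surjectivity, and shows that they generate $G^3$. Since $u\Theta$ preserves $G$, \eqref{eq:rho} implies that
\[
\Theta e_1 = -\half e_1 + \beta(u)\, u^{-1}e_2, \qquad \beta \in \C[[u]].
\]
Also, $\Theta(u^{-1}e_2) = -\half u^{-1}e_2$. Let $\tilde{G}$ be the $\C[[u]]$-module spanned by $e_1$ and $u^{-1}e_2$. It contains $G^3$ and is preserved by $\Theta$. We have $(\Theta+\half)^2\tilde{G} \subset u\tilde{G}$, and $(\Theta-\half)^2u\tilde{G} \subset u^2\tilde{G} \subset uG^3$. \qed

\section{Minimal exponents\label{sec:exponent}}

In this section, $(X,W)$ is any Landau-Ginzburg model. We recall the microlocal $V$-filtration from \cite{saito94} and \cite[Section 1.1]{mss20}. Let $B = \O_X[u,u^{-1}]$, considered as a $\EuScript{D}_X$-module on which a vector field $\xi$ acts by $\xi - \xi(W)/u$. It has an increasing filtration $F_kB = u^{-k}\O_X[u]$, and a $\EuScript{D}_X$-linear endomorphism $\theta = u\partial_u + W/u$. In the notation of the references, $u = \partial_t^{-1}$ and $\theta = \partial_tt$. There is an exhaustive decreasing filtration $V^\alpha B$ by $\theta$-invariant $\EuScript{D}_X$-submodules, indexed discretely by rational numbers, with the following properties.
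\begin{itemize}
\item $uV^\alpha B = V^{\alpha+1}B$, and $\theta - \alpha$ is nilpotent on $\gr_V^\alpha B$.
\item Up to a shift of $F$, $(\gr_V^\alpha B,F)$ is a direct summand of the filtered $\EuScript{D}_X$-module underlying the mixed Hodge module of vanishing cycles of $W$. In particular, it is supported on $Z$.
\end{itemize}
The {\em minimal exponent} $\tilde\alpha_p(W)$ at $p \in Z$ is the largest $\alpha$ such that $1 \in V^\alpha B$ near $p$. It is unchanged under smooth pullback. We will use three standard facts \cite{saito94,mss20,mp20}:
\begin{itemize}
\item The log canonical threshold at $p$ is $\min(\tilde\alpha_p,1)$.
\item Adding the square of a new variable increases $\tilde\alpha_p$ by $\half$.
\item A function of $r$ variables with multiplicity $d \geq 2$ at $p$ has $\tilde\alpha_p \leq r/d$.
\end{itemize}

\begin{proposition} \label{th:exponent}
Suppose that $Z$ is nonempty and proper, and set $\alpha = \min_{p \in Z} \tilde\alpha_p(W)$. Let $e \in G^n$ be a class whose image in $H^0(Z,K_X|Z)$ vanishes nowhere. If $b$ is a polynomial such that $b(\Theta)e \in uG$, then $b(\alpha - n/2) = 0$.
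\end{proposition}

\proof By definition, $u^k\O_X \subset V^{\alpha+k}B$ for all $k$. Hence $F_{-1}\gr_V^\alpha B = 0$, and $F_0\gr_V^\alpha B = \O_X/J$ for an ideal $J \neq \O_X$. This ideal contains the Jacobian ideal, because $\xi(W) = -u\,(\xi \cdot 1)$ lies in $V^{\alpha+1}B$. Therefore, $e$ determines a nonzero section $s$ of $K_X \otimes \O_X/J$.

Write $\DR$ for the de Rham complex, placed in degrees $0,\dots,n$. Consider the maps
\begin{equation} \label{eq:injections}
H^0(X,K_X \otimes \O_X/J) \longrightarrow H^n(X,\DR(\gr_V^\alpha B)) \longrightarrow H^n(X,\DR(B/V^{>\alpha}B)).
\end{equation}
The first one is induced by the inclusion of the lowest step of the Hodge filtration. It is injective by Saito's strictness theorem \cite{saito90}, which says that the Hodge spectral sequence of a mixed Hodge module with proper support degenerates. The kernel of the second map is a quotient of $H^{n-1}(X,\DR(B/V^\alpha B))$. That space is a sum of generalized eigenspaces of $\theta$ with eigenvalues less than $\alpha$, whereas $\theta - \alpha$ is nilpotent on the middle term of \eqref{eq:injections}. So the second map is injective as well. The image $\bar{s}$ of $s$ in the last term is thus a nonzero generalized eigenvector of $\theta$, with eigenvalue $\alpha$.

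Multiplying $j$-forms by $u^{n-j}$ defines a chain map
\[
\phi: \big(\Omega_X^\bullet((u)), ud - dW \wedge \cdot\big) \longrightarrow \DR(B/V^{>\alpha}B).
\]
This makes sense because positive powers of $u$ map to zero in the target. On $\Omega_X^\bullet[[u]]$, it retains only the constant term of the $n$-form component. Hence $\phi(uG) = 0$ and $\phi(e) = \bar{s}$. Under $\phi$, the operator $\theta$ corresponds to $u\partial_u + W/u + n-j$. In total degree $j+k = n$, this equals $\Theta + n/2$. Our assumption therefore gives $b(\theta - n/2)\bar{s} = 0$, and the claim follows. \qed

\begin{corollary} \label{th:bound}
If \eqref{eq:enhanced} holds, then $\tilde\alpha_p(W) \geq (n-1)/2$ for all $p \in Z$.
\end{corollary}

\proof By Theorem \ref{th:efimov}, both conclusions of Proposition \ref{th:lattice} hold for $(X,W)$. The first one allows us to lift the class from Lemma \ref{th:cy} to some $e \in G^n$. The second one, together with Lemma \ref{th:proper} and Proposition \ref{th:exponent}, shows that $\alpha - n/2 = \pm\half$. \qed

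\section{The shape of the critical locus\label{sec:end}}

The next lemma could be read off from the list of semi-log-canonical hypersurface singularities in \cite{lr12}, but a direct proof is short.

\begin{lemma} \label{th:lc}
Suppose that $n \geq 3$, and that $\tilde\alpha_p(W) \geq (n-1)/2$ for all $p \in Z$. Then $\dim Z \leq 1$, and $Z$ is generically smooth along each one-dimensional component. If $Z$ is reduced and of pure dimension one, each of its singular points is formally isomorphic to the union of the three axes.
\end{lemma}

\proof Let $r$ be the corank of the Hessian at $p$, which is also the embedding dimension of $Z$. \'Etale locally, $W$ is the sum of $n-r$ squares and of a function of $r$ variables which vanishes to third order. Hence $(n-1)/2 \leq (n-r)/2 + r/3$, which means that $r \leq 3$. We can therefore write $W$ as the sum of $n-3$ squares and a function $f(x_1,x_2,x_3)$, whose critical scheme is $Z$. Our assumption implies that $f$ is nonzero and has log canonical threshold $1$. In particular $f$ is reduced, so $\dim Z \leq 1$. Moreover, if we give nonnegative weights to local coordinates, the weighted order of $f$ is at most the sum of the weights.

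Suppose that the Hessian of $f$ has rank at most one along a curve in $Z$. At a general point of that curve, there are coordinates in which $f \in (x_1^2,x_1x_2^2,x_2^3)$. The weights $(3,2,0)$ give a contradiction. Hence the rank is generically two, and $Z$ is generically smooth along the curve.

Now let $Z$ be a reduced curve and $p$ a singular point, so that $r$ is $2$ or $3$. If $r = 2$, then $Z$ is a plane curve $\{\psi = 0\}$, and is the critical scheme of a function of two variables. That function is singular along $Z$, hence divisible by $\psi^2$. Since $\psi$ is singular at $p$, its Jacobian ideal lies in the product of $(\psi)$ and the maximal ideal. But that Jacobian ideal must equal $(\psi)$, a contradiction.

Hence $r = 3$, and the Taylor series of $f$ starts with a cubic form $f_3$. Suppose that $f_3$ is zero, or defines a plane cubic with a singular point which is not a node. After a linear change of coordinates, $f_3$ is then a combination of $x_1^2x_3$ and of monomials in $x_1,x_2$. For the weights $(15,14,10)$, whose sum is $39$, the order of $f$ would be at least $40$. So the cubic is nodal, and the derivatives of $f_3$ cut out the reduced set of nodes in $\C P^2$. There are at most three nodes.

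The projectivized tangent cone of $Z$ is a subscheme of this set. Hence $Z$ consists of at most three smooth branches with distinct tangent lines. Since its embedding dimension is three, there are exactly three branches. The cubic is then a triangle, so the three tangent directions are linearly independent. This is the desired statement. \qed

We can now finish the proof of Theorem \ref{th:main}. Assume (i), so that \eqref{eq:enhanced} holds. By Lemmas \ref{th:proper} and \ref{th:cy}, $Z$ is proper, $n$ is odd, and $K_X|Z$ is trivial. By Theorem \ref{th:efimov} and \eqref{eq:g2g}, the odd and even parts of $H^*(X,\scrK)$ have dimensions $2$ and $2g$. If $Z$ were finite, the even part would vanish. Hence $Z$ is infinite, and $n \geq 3$. Corollary \ref{th:bound} and Lemma \ref{th:lc} show that $\dim Z = 1$. Lemma \ref{th:koszul} then gives
\[
h^0(\O_Z) + h^1(\omega_Z) = 2, \qquad h^1(\O_Z) = g.
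\]
Both summands in the first equation are positive, so $h^0(\O_Z) = 1$. This implies that $Z$ is connected, and that $\O_Z$ has no nonzero sections with finite support. Being generically smooth, $Z$ is therefore a reduced curve. By Lemma \ref{th:lc}, its singular points are unions of three axes, and Lemma \ref{th:normal-form} describes $W$ near them.

Let $C$ be the normalization of a component of $Z$. Denote its genus by $\gamma$, and the number of its points lying over singular points of $Z$ by $k$. The map $C \rightarrow X$ is an immersion; let $N$ be its normal bundle. The determinant of the Hessian is a section of $(\det N)^{-2}$. By \eqref{eq:model}, it has a double zero at each of the $k$ points, and it has no other zeros. Hence $\deg N = -k$, and
\[
0 = \deg(K_X|C) = 2\gamma - 2 + k.
\]
If $(\gamma,k) = (1,0)$, then $Z = C$ is an elliptic curve, contradicting $h^1(\O_Z) = g \geq 2$. Hence $(\gamma,k) = (0,2)$ for every component. This shows that $Z$ is a trivalent curve, and its genus is $h^1(\O_Z) = g$. We have established (iii), which completes the proof of Theorem \ref{th:main}.

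\end{document}
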